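\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,geometry,enumerate}

\title[Braid Groups Acting on Moduli of Parabolic Bundles]{Spectral Gap and Orbit Closures for Braid Groups Acting on Moduli Spaces of Parabolic Bundles on the Riemann Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{nonumnotation}{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathcal{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Lie}{Lie}

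\begin{document}
\maketitle

\centerline{\bf Abstract}
\vspace{0.3in}

We prove that the pure mapping class group of the marked sphere acts with a spectral gap on the moduli space of rank 2 parabolic bundles, for any number of points and any weights. The same holds in every rank for generic weights, provided all but two of the local monodromies are complex reflections. In the latter case we also prove that every orbit closure is the closure of a semialgebraic symplectic submanifold. Both results rest on an algebraic theorem: at every irreducible representation of this type, the differentials of the class functions of simple closed curves span the cotangent space. We deduce the gap using microlocal defect measures, and treat the singular points in rank 2 by studying a group generated by complex reflections.

\section{Introduction}

Given conjugacy classes $C_1,\ldots,C_n$ in $\U(r)$, with $n\geq4$, let
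$$\R=\{(T_1,\ldots,T_n)\in C_1\times\cdots\times C_n\;|\;T_1\cdots T_n=1\}/\U(r).$$
By the theorem of Mehta and Seshadri \cite{MS}, this is a moduli space of semistable parabolic bundles on the Riemann sphere. We assume throughout that the locus $\R^*$ of irreducible tuples is nonempty. It is then a connected symplectic manifold of finite volume, and we write $\nu$ for its normalized volume. The pure mapping class group $\Gamma$ of the marked sphere, a quotient of the pure braid group, acts on $\R$ and preserves the symplectic form.

The most studied example is the space $\R_{0,n}$ of traceless $\SU(2)$ representations with $n$ odd, which underlies singular instanton homology. Street \cite{Street} computed its cohomology ring, and the deformations of this ring arising in Floer theory are treated in \cite{XZ,KM2}. The group $\Gamma$ fixes Street's generators, so it acts trivially on cohomology. Nevertheless, Daemi and Scaduto \cite{DS} have shown that it injects into the symplectic mapping class group. Here we ask how thoroughly $\Gamma$ mixes the moduli space. Goldman \cite{G97} proved that the action is ergodic in rank 2. We prove a uniform version of this, which extends to arbitrary rank.

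Call a conjugacy class a \emph{reflection class} if its elements have exactly two distinct eigenvalues, one of which is simple. The parabolic structure at such a point is a single line or hyperplane. Call the classes \emph{generic} if $\R=\R^*$.

\begin{thm}\label{thm_gap}
Suppose that either
\begin{enumerate}[(a)]
\item $r=2$, and the classes are arbitrary; or
\item $r$ is arbitrary, the classes are generic, and all but at most two of them are reflection classes.
\end{enumerate}
Then the action of $\Gamma$ on $(\R,\nu)$ has a spectral gap. That is, for each finite generating set $S\subset\Gamma$ there is $\kappa>0$ such that
$$\max_{\phi\in S}\|F\circ\phi-F\|_2\geq\kappa\|F\|_2\qquad\text{for all }F\in L^2(\R,\nu)\text{ with }\textstyle\int F\,d\nu=0.$$
\end{thm}

Case (a) includes the singular spaces $\R_{0,n}$ with $n$ even. Case (b) includes the smooth spaces with reflection holonomy that arise in the $\SU(r)$ knot homology of \cite{KM1}. It imposes no bound on $r$ in terms of $n$. For instance, when $n=4$, two regular classes and two reflection classes give actions of the free group of rank two on manifolds of dimension $2r-2$.

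By the criterion of Rosenblatt and Schmidt \cite{Ros,Sch}, the theorem solves the Ruziewicz problem for these actions. It also implies that a lazy symmetric random walk on $\Gamma$ acts with norm less than one on functions of mean zero. Thus we have:

\begin{cor}
Under either hypothesis, integration against $\nu$ is the only $\Gamma$-invariant mean on $L^\infty(\R,\nu)$. If $\beta_k$ is a product of $k$ independent uniform elements of a finite symmetric generating set containing $1$, then for some $\theta<1$ and all $F\in L^2(\R,\nu)$,
$$\Big\|\,\mathbb{E}(F\circ\beta_k)-\textstyle\int F\,d\nu\,\Big\|_2\leq\theta^k\|F\|_2.$$
\end{cor}

Our second result concerns individual orbits, and is in the spirit of Ratner's theorem on unipotent flows \cite{Ratner}. Trace functions embed $\R$ as a semialgebraic subset of a Euclidean space.

\begin{thm}\label{thm_orbits}
Under hypothesis (b), the closure of every $\Gamma$-orbit is the closure of a semialgebraic symplectic submanifold of $\R$. Every Zariski dense orbit is dense.
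\end{thm}

Our starting point is the method of Goldman and Xia \cite{GX}, who deduce ergodicity for $\SU(2)$ from the fact that traces of simple closed curves generate all trace functions. That fact comes from the trace identity for $2\times2$ matrices. In \S\ref{sec_traces} we prove an infinitesimal substitute in every rank, valid at every irreducible point. It follows that every nonzero tangent vector is stretched without bound by some Dehn twist, so that there is no invariant probability measure on the space of tangent directions. A sequence of almost invariant functions would produce such a measure, unless it concentrated at singular points. We exclude concentration in \S\ref{sec_rank2}. Theorem \ref{thm_orbits} comes from applying the same stretching to pairs of nearby points.

The closest earlier results known to us are the following. Pickrell and Xia \cite{PX} study ergodicity for general compact groups in positive genus. In rank 2, orbit closures are studied in \cite{PrX,CL,GT}, and stationary measures for the four-holed sphere in \cite{CDM}. The use of twists to exclude invariant measures on tangent directions appears in the work of Cantat and Dujardin \cite{CD} on complex surfaces. DeWitt and Dolgopyat \cite{DD} show that expansion of covectors on average gives an essential spectral gap, and \S\ref{sec_defect} is a soft form of their principle. We therefore claim no originality for that step, or for the smooth two dimensional case $r=2$, $n=4$.

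We do not settle the problem for all conjugacy classes. With three unrestricted classes our algebraic theorem is false (Remark \ref{rem_sharp}), and we do not know whether the gap persists. Our proof also gives no value for $\kappa$.

\section{Preliminaries}

This section fixes notation for the braid action and recalls the relation between twisting and the symplectic form $\omega$.

\subsection{Braids and Simple Closed Curves}

Let $\pi$ be the fundamental group of the punctured sphere. We identify a tuple $(T_1,\ldots,T_n)$ with the representation $\rho$ of $\pi$ that takes these values on the standard generators. A \emph{Hurwitz move} replaces two consecutive entries $(X,Y)$ of a tuple by $(XYX^{-1},X)$ or by $(Y,Y^{-1}XY)$. These moves come from homeomorphisms of the punctured sphere. A suitable sequence of them, the full twist, conjugates a block of consecutive entries by the product of that block.

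\begin{definition}
A tuple is \emph{admissible} for $\rho$ if it is obtained from $(T_1,\ldots,T_n)$ by applying Hurwitz moves and then deleting some entries.
\end{definition}

The product of an admissible tuple is the holonomy around a simple closed curve. Any subtuple can be moved unchanged to the front of a tuple by Hurwitz moves. Hence admissibility is preserved both by deletions and by Hurwitz moves.

\subsection{Twisting}\label{sec_twist}

Let $\gamma$ be an essential simple closed curve. It gives a splitting $\pi=\pi'*_{\langle\gamma\rangle}\pi''$. Put $D=\rho(\gamma)$, and let $\g^D$ be the centralizer of $D$ in the Lie algebra of $\U(r)$. For a unitary matrix $t$ commuting with $D$, let $t\cdot\rho$ be the representation equal to $\rho$ on $\pi'$ and to $t\rho t^{-1}$ on $\pi''$. The Dehn twist $\tau=\tau_\gamma$, taken in the appropriate direction, acts by
$$\tau^k\rho=D^k\cdot\rho.$$
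The closure of a $\tau$-orbit is therefore an orbit of the compact group $\overline{\langle D\rangle}$, and $\tau$ acts minimally on it. Twisting by a matrix that is scalar on each eigenspace of $D$ does not change the centralizer of $\rho$, so it preserves irreducibility.

\vspace{12pt}

\noindent\textbf{Duality.} Suppose $\rho$ is irreducible. Define linear maps
$$\iota_\gamma:\g^D\to T_{[\rho]}\R^*,\qquad p_\gamma:T_{[\rho]}\R^*\to\g^D$$
as follows. The vector $\iota_\gamma\xi$ is the tangent to $s\mapsto\exp(s\xi)\cdot\rho$. If $u$ is the tangent to a path $\rho_s$, then $p_\gamma u$ is the orthogonal projection to $\g^D$ of $\frac{d}{ds}\big|_0\rho_s(\gamma)D^{-1}$. The form $\omega$ is the cup product on parabolic cohomology, and $\iota_\gamma\xi$ is Poincar\'e dual to the cycle $\gamma\otimes\xi$. With suitable normalizations, this gives Goldman's formula \cite{G86,GHJW}:
\begin{equation}\label{duality}
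\omega(\iota_\gamma\xi,u)=\langle\xi,p_\gamma u\rangle.
\end{equation}

\vspace{12pt}

\noindent\textbf{Curve Functions.} By a \emph{curve function} for $\gamma$ we mean the real or imaginary part of $\Tr(\rho(\gamma)^m)$ for some $m\geq1$. The differential of such a function $f$ has the form $df(u)=\langle\eta,p_\gamma u\rangle$, where $\eta$ depends only on $D$ and is scalar on its eigenspaces. By (\ref{duality}), the Hamiltonian flow of $f$ is $\rho\mapsto\exp(s\eta)\cdot\rho$.

\section{Traces of Simple Closed Curves}\label{sec_traces}

The goal of this section is the following statement, which needs no genericity.

\begin{thm}\label{thm_span}
Suppose all but at most two of the $C_k$ are reflection classes. Then at every point of $\R^*$, the differentials of the curve functions span the cotangent space.
\end{thm}

\begin{nonumnotation}
Fix a smooth path $\rho_s$ of representations with holonomies in the $C_k$. Suppose that $\rho_0$ is irreducible and that the tangent vector at $s=0$ is killed by the differentials of all curve functions. We must show that this vector is zero in $T\R^*$. Call a function of $s$ \emph{stationary} if its derivative vanishes at $0$. Thus the characteristic polynomial of the product of any admissible tuple is stationary. Statements that a quantity is zero or nonzero refer to $s=0$.

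Multiplying by constant scalars, we write each entry lying in a reflection class as
$$A=1+a\,vv^*,$$
where $v=v(s)$ is a smooth unit vector and $a=\lambda-1\neq0$ is constant.
\end{nonumnotation}

\subsection{One and Two Reflections}

\begin{lemma}\label{lem_one}
Let $X$ be a path of unitary matrices and $A=1+a\,vv^*$. If the characteristic polynomials of $X$ and $XA$ are stationary, then so is $v^*X^kv$ for every $k\in\ZZ$.
\end{lemma}
\begin{proof}
We have $\det(1-tXA)/\det(1-tX)=1-a\sum_{k\geq1}t^k\,v^*X^kv$. The case $k<0$ follows by complex conjugation.
\end{proof}

The main computation takes place on a four-holed sphere.

\begin{lemma}\label{lem_two}
Let $(B,A,A')$ be admissible, with $A=1+a\,vv^*$ and $A'=1+b\,ww^*$. If $v^*w$ is stationary and nonzero, then $w^*B^kv$ is stationary for every $k\in\ZZ$.
\end{lemma}
\begin{proof}
Put
$$D=BA,\qquad w_j=D^jw,\qquad f(j)=v^*w_j.$$
Full twists on the first two entries show that $(B,A,D^jA'D^{-j})$ is conjugate to an admissible tuple for every $j\in\ZZ$. By Lemma \ref{lem_one}, the quantities
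$$v^*B^mv,\qquad w^*D^mw,\qquad w_j^*B^mw_j$$
are all stationary. For $m\geq0$, define
$$x_m(k)=\frac{d}{ds}\Big|_{s=0}\Big(\overline{f(k-m)}\,f(k)\Big).$$
We show by induction on $m$ that $x_m$ vanishes identically. For $m=0$ this follows from
$$\Tr(AD^jA'D^{-j})=r+a+b+ab\,|f(j)|^2.$$

Since $Dv=\lambda Bv$ and $DB^lv=B^{l+1}v+a(v^*B^lv)Bv$, we can write
\begin{equation}\label{triangular}
B^lv=\sum_{q=1}^lc_{l,q}D^qv\qquad(l\geq1),
\end{equation}
with stationary coefficients and $c_{l,l}=\lambda^{-1}$. The telescoping identity
$$B^m-D^m=-a\sum_{p=0}^{m-1}B^{m-p}vv^*D^p$$
then gives
\begin{equation}\label{window}
w_j^*B^mw_j-w^*D^mw=-a\sum_{p=0}^{m-1}\sum_{q=1}^{m-p}c_{m-p,q}\,\overline{f(j-q)}\,f(j+p).
\end{equation}
Suppose $m\geq1$ and $x_0,\ldots,x_{m-1}$ vanish. When we differentiate (\ref{window}), only the terms with $p+q=m$ survive, so
$$x_m(j)+x_m(j+1)+\cdots+x_m(j+m-1)=0\qquad\text{for all }j.$$
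Hence $x_m$ has period $m$. If it is not identically zero, it is nonzero on at least two residue classes modulo $m$.

Suppose $x_m(k)\neq0$. For $k-m<c<k$, differentiating
$$\Big(\overline{f(k-m)}f(c)\Big)\Big(\overline{f(c)}f(k)\Big)=|f(c)|^2\cdot\overline{f(k-m)}f(k)$$
gives $0=|f(c)|^2x_m(k)$, and so $f(c)=0$. By periodicity of $x_m$, the function $f$ vanishes outside $k+m\ZZ$. This cannot hold for two different residue classes, because $f(0)\neq0$. The induction is complete.

It follows that $\overline{f(0)}f(k)$ is stationary for all $k\in\ZZ$, and hence so is $f(k)$. By (\ref{triangular}), $w^*B^lv$ is stationary for $l\geq0$. The characteristic polynomial of $B$ is stationary, so the Cayley--Hamilton theorem gives the case $l<0$.
\end{proof}

\subsection{A Good System of Generators}

To apply Lemma \ref{lem_two} we need nonzero inner products. Irreducibility supplies them after braiding.

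\begin{lemma}\label{lem_star}
There is an admissible tuple $(B,A_1,\ldots,A_{n-2})$, with $A_i=1+a_iv_iv_i^*$, such that $v_1^*v_i\neq0$ for all $i$.
\end{lemma}
\begin{proof}
Move the two unrestricted entries to the first and last positions, and delete the last. This gives an admissible tuple of the stated shape. Any admissible tuple of length $n-1$ is irreducible at $s=0$, since the deleted entry is determined by the others. Call $v_i$ \emph{near} if $v_1^*v_i\neq0$, and \emph{far} otherwise. Choose a tuple with the largest possible number $p$ of near vectors.

We claim that in any such tuple every far vector is orthogonal to every near vector. Suppose first that a near vector $y$ and a far vector $y'$ occupy adjacent positions among $v_2,\ldots,v_{n-2}$. There is a Hurwitz move that exchanges their positions, keeps $y$, and replaces $y'$ by $y'+c(y^*y')y$ with $c\neq0$. By maximality the new vector is still far, so $y^*y'=0$ and the move is a plain transposition. We can therefore realize every interleaving of the near and far vectors among $v_2,\ldots,v_{n-2}$. Any near and any far vector in this list are adjacent in some interleaving, which proves the claim.

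Now put the near vectors first, and let $D=BA_1\cdots A_p$. Conjugating the first $p+1$ entries by $D^k$ gives another admissible tuple with at least $p$ near vectors. By maximality and the claim, the far vectors are orthogonal to
$$W=\mathrm{span}\{D^kv_i\;|\;k\in\ZZ,\ i\leq p\}.$$
This subspace is invariant under $D$ and $A_1,\ldots,A_p$, and hence under $B$. The remaining $A_i$ act on it as the identity. By irreducibility $W=\CC^r$, so there are no far vectors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_span}]
Take the tuple of Lemma \ref{lem_star}. The traces $\Tr(A_iA_j)$ show that each $|v_i^*v_j|^2$ is stationary. Choose the phases of the $v_i(s)$ so that $v_1^*v_i$ is positive for small $s$. It is then stationary. For $1<i<j$, the trace $\Tr(A_1A_iA_j)$ is a sum of stationary terms and
$$a_1a_ia_j(v_1^*v_i)(v_i^*v_j)(v_j^*v_1).$$
Thus every $v_i^*v_j$ is stationary.

Next we show that every $v_j^*B^kv_i$ is stationary. For $i=j$ this is Lemma \ref{lem_one}. For $i<j$ with $v_i^*v_j\neq0$, and in particular for $i=1$, it is Lemma \ref{lem_two}. If $1<i<j$ and $v_i^*v_j=0$, apply Lemma \ref{lem_two} to the admissible tuple $(B,A_1A_iA_1^{-1},A_j)$. Its vectors are
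$$A_1v_i=v_i+a_1(v_1^*v_i)v_1\qquad\text{and}\qquad v_j,$$
whose inner product is stationary and nonzero. So $v_j^*B^kA_1v_i$ is stationary, and subtracting the term in $v_1$ gives the assertion. The case $i>j$ follows by conjugation.

The trace of any word in $B$ and the $A_i$ is a polynomial in these quantities and the $\Tr(B^k)$. Hence $\Tr\rho_s(x)$ is stationary for all $x$ in the group algebra $\CC\pi$. By Burnside's theorem, $\rho_0$ maps $\CC\pi$ onto the full matrix algebra. If $\rho_0(x)=0$, then $\Tr(\dot\rho(x)\rho_0(y))=0$ for all $y$, and so $\dot\rho(x)=0$. Thus $\dot\rho$ defines a derivation of the matrix algebra. It is inner, and by unitarity it is given by a skew-hermitian matrix. The path is therefore tangent to a conjugation orbit.
\end{proof}

\begin{remark}\label{rem_sharp}
The number two in Theorem \ref{thm_span} cannot be increased. Take a connected cover of the sphere of positive genus, branched over three of the marked points. Push forward a unitary character that is ramified at exactly one point above each of the other marked points. For a general character the result is irreducible, and its monodromy at the other points is a reflection. Every simple closed curve bounds a disk containing at most one branch point. Hence tensoring with unramified characters of the cover changes no curve function, although it moves the point of $\R^*$.
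\end{remark}

\section{The Spectral Gap}

In this section we assume the hypothesis of Theorem \ref{thm_span}. This loses nothing in rank 2. There every noncentral class is a reflection class, and a central class can be absorbed into another class. The action then factors through the surjection of mapping class groups that forgets the corresponding point. If fewer than four points remain, $\R^*$ is a single point.

\subsection{Two Consequences of Spanning}

The first follows the argument of \cite{GX}.

\begin{prop}\label{prop_ergodic}
The action of $\Gamma$ on $(\R^*,\nu)$ is ergodic.
\end{prop}
\begin{proof}
Fix $\gamma$ and a curve function $f$ for it. We claim that for almost every $x$, the Hamiltonian flow line of $f$ through $x$ lies in the closure of the $\tau$-orbit of $x$.

Outside a proper analytic subset, $\rho(\gamma)$ has a constant number $q$ of distinct eigenvalues. On a small connected open set $U$ there, these define an analytic map $\mu:U\to(S^1)^q$. The torus $(S^1)^q$ acts smoothly on the saturation of $U$, by twisting with matrices that are scalar on the eigenspaces. Let $T_U$ be the closed subgroup generated by $\mu(U)$. Each nontrivial character of $T_U$ takes the value $1$ at $\mu(x)$ only on a proper analytic subset of $U$. So for almost every $x\in U$, the closure of the $\tau$-orbit of $x$ is $T_U\cdot x$.

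On $U$ the map $p_\gamma$ is the logarithmic derivative of $\mu$, so it takes values in $\Lie T_U$. Write the element $\eta$ of \S\ref{sec_twist} as $\eta_1+\eta_2$, with $\eta_1\in\Lie T_U$ and $\eta_2\perp\Lie T_U$. By (\ref{duality}) we have $\iota_\gamma\eta_2=0$, so $\exp(s\eta_2)$ fixes $x$. This proves the claim.

For a continuous function $h$ on $\R$, the limit $\bar h$ of its Birkhoff averages under $\tau$ is its average over orbit closures. By the claim, $\bar h$ is invariant under the flow of $f$ as an element of $L^2$. By the mean ergodic theorem, the same holds for every $\tau$-invariant function in $L^2$. A $\Gamma$-invariant function is thus killed, as a distribution, by the Hamiltonian fields of all curve functions. These span the tangent bundle of the connected manifold $\R^*$, so the function is constant.
\end{proof}

\begin{prop}\label{prop_nomeasure}
There is no $\Gamma$-invariant probability measure on the projectivized tangent bundle $\PP(T\R^*)$.
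\end{prop}
\begin{proof}
Fix a Riemannian metric. We first show that if $\xi=p_\gamma u$ is nonzero, then $|\tau^k_*u|\to\infty$. After conjugation, $u$ is represented by a path with $\rho_s(\gamma)=\exp(s\xi)D+O(s^2)$. For each fixed $k$ we then have $\rho_s(\gamma)^k=\exp(sk\xi)D^k+O(s^2)$. Differentiating $\tau^k\rho_s$ gives
$$\tau^k_*u=b_k+k\,\iota_k,$$
where $\iota_k$ is the vector $\iota_\gamma\xi$ at $\tau^k\rho$, and $b_k$ is obtained from $\dot\rho$ by conjugating its values on $\pi''$ by $D^k$. The points $\tau^k[\rho]$ stay in a compact subset of $\R^*$, and the $b_k$ are bounded. Twisting does not change the holonomy around $\gamma$, so (\ref{duality}) gives
$$\omega(\iota_k,b_k)=\omega(\iota_k,\tau_*^ku)=|\xi|^2.$$
Hence $|\iota_k|$ is bounded below, and $|\tau_*^ku|\to\infty$.

For a curve function $f$ of $\gamma$, put $h[u]=\min(1,|df(u)|/|u|)$. Since $f\circ\tau=f$, we have shown that $h\circ\tau_*^k\to0$ pointwise. By dominated convergence, $h$ has integral zero for any invariant probability measure. Such a measure is therefore carried by the directions killed by every $df$. By Theorem \ref{thm_span} there are none.
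\end{proof}

\subsection{Almost Invariant Functions}\label{sec_defect}

We use the following theorem of G\'erard and Tartar \cite{Ger,Tar}. Let $X$ be a manifold with a smooth positive density, and let $F_k\to0$ weakly in $L^2(X)$. After passing to a subsequence, there is a positive Radon measure $\sigma$ on the cosphere bundle $S^*X$ such that
\begin{equation}\label{defect}
\langle PF_k,F_k\rangle\longrightarrow\int_{S^*X}\mathrm{symb}(P)\,d\sigma
\end{equation}
for every classical pseudodifferential operator $P$ of order zero with compactly supported kernel. Here $\mathrm{symb}(P)$ is the principal symbol.

Call $F_k\in L^2(\R,\nu)$ an \emph{almost invariant sequence} if each $F_k$ has mean zero and norm one, and $\|F_k\circ\phi-F_k\|_2\to0$ for every $\phi\in\Gamma$. The spectral gap fails exactly when such a sequence exists.

\begin{prop}\label{prop_escape}
If $F_k$ is an almost invariant sequence, then every weak limit of the probability measures $|F_k|^2\nu$ on $\R$ is supported on $\R\setminus\R^*$.
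\end{prop}
\begin{proof}
A weak limit of the $F_k$ in $L^2$ is invariant and has mean zero. By Proposition \ref{prop_ergodic}, $F_k\to0$ weakly. Pass to a subsequence along which $|F_k|^2\nu$ converges to the given limit and (\ref{defect}) holds on $X=\R^*$. Taking $P$ to be a multiplication operator shows that $\sigma$ projects to the restriction of that limit to $\R^*$. In particular, $\sigma$ is finite.

Let $V$ be the unitary operator defined by some $\phi\in\Gamma$. Then $V^*PV$ is an operator of the same kind as $P$, and its symbol is the transport of $\mathrm{symb}(P)$ by $\phi$. Since $VF_k-F_k\to0$, both operators give the same limit in (\ref{defect}). Thus $\sigma$ is $\Gamma$-invariant. The form $\omega$ identifies $T^*\R^*$ equivariantly with $T\R^*$, so Proposition \ref{prop_nomeasure} forces $\sigma=0$.
\end{proof}

When $\R=\R^*$ there can be no almost invariant sequence. This proves Theorem \ref{thm_gap}(b).

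\section{The Case $r=2$}\label{sec_rank2}

After multiplying by scalars, we may take the $C_k$ to be noncentral classes in $\SU(2)$, with $n\geq4$. There are finitely many reducible points, and it remains to show that no mass accumulates at one of them.

Let $M=\prod C_k$, and let $\Phi:M\to\SU(2)$ be the product map. The pure braid group acts smoothly on $M$, commuting with conjugation and preserving $\Phi$. Let $\rho_0\in\Phi^{-1}(1)$ be a tuple of diagonal matrices. Its conjugation orbit $O$ is fixed pointwise by pure braids.

Near $\rho_0$, each $T_k$ is determined by its eigenline $[1:w_k]$ close to $[1:0]$. In the coordinates $w\in\CC^n$, the diagonal circle acts by scalars, and $T_{\rho_0}O$ is the complex line spanned by $(1,\ldots,1)$. To first order, $T_k$ acts on the affine chart of $\PP^1$ as the rotation
\begin{equation}\label{rotation}
R_k(y)=w_k+z_k(y-w_k),
\end{equation}
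where $z_k\neq1$ is a ratio of the eigenvalues of $T_k$, and $z_1\cdots z_n=1$.

By equivariance under the circle, $\log\Phi$ has lower left entry $\ell(w)+O(|w|^2)$ and upper left entry $iQ(w)+O(|w|^3)$. Here $Q$ is a hermitian form, and
$$\ell(w)=\sum_kz_1\cdots z_{k-1}(1-z_k)w_k$$
is the translation $R_1\cdots R_n$. Both are preserved by the linearized action of pure braids. A neighborhood of $\Phi^{-1}(1)$ in $M$ is a Hamiltonian space with moment map $\log\Phi$ \cite{GHJW,AMM}. Hence
$$H=\ker\ell/\CC(1,\ldots,1)$$
is the symplectic slice at $\rho_0$, and $Q$ is a nonzero multiple of the moment map for scalar multiplication on it. In particular, $Q$ descends to a nondegenerate form on $H$. The following is proved in the appendix.

\begin{lemma}\label{lem_null}
No probability measure on the null cone $\{Q=0\}\subset\PP(H)$ is invariant under the pure braid group.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm_gap}(a)]
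Suppose $F_k$ is an almost invariant sequence. By Proposition \ref{prop_escape}, we may assume that $|F_k|^2\nu$ converges to a measure with an atom at some reducible point $[\rho_0]$. Let $\widehat M$ be obtained from $M$ by replacing $O$ with its normal sphere bundle. Pure braids act continuously on the compact space $\widehat M/\SU(2)$. This space contains $\R^*$, and its fiber over $[\rho_0]$ is the complex projective space $\PP(T_{\rho_0}M/T_{\rho_0}O)$, with the linearized action.

The measures $|F_k|^2\nu$ are almost invariant in total variation. A weak limit on $\widehat M/\SU(2)$ is therefore invariant, and it gives positive mass to this fiber. By the expansion of $\log\Phi$, every point of the fiber in the closure of $\R^*$ satisfies $\ell=Q=0$. This contradicts Lemma \ref{lem_null}.
\end{proof}

\section{Orbit Closures}

We now assume hypothesis (b). Embed $\R$ in a Euclidean space by the real and imaginary parts of finitely many traces that generate all traces. It is a compact Nash submanifold, and $\Gamma$ acts by polynomial maps. The induced Zariski topology is Noetherian, and a semialgebraic set has the same dimension as its Zariski closure.

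By Theorem \ref{thm_span} and compactness, there is a finite set of curves $\gamma$ such that the maps $p_\gamma$ are jointly injective at every point. We use only these curves. For each one, let $\mu(x)$ be the diagonal matrix conjugate to the holonomy of $x$ around $\gamma$, with entries ordered by argument in $[0,2\pi)$. This is a semialgebraic map. A diagonal unitary matrix that is scalar on the eigenspaces of $\mu(x)$ acts on the fiber $\mu^{-1}(\mu(x))$ by twisting.

\begin{lemma}\label{lem_regular}
Let $Z\subset\R$ be closed, semialgebraic and $\Gamma$-invariant, of dimension $d$. There is a $d$-dimensional Nash manifold $Z^0$, open in $Z$, with $\dim(Z\setminus Z^0)<d$, each of whose components $U$ has the following properties.
\begin{enumerate}[(i)]
\item For each $\gamma$, the map $\mu$ is Nash on $U$, and the pattern of equalities among its entries is constant.
\item The closed group $T_{U,\gamma}$ generated by $\mu(U)$ preserves $Z\cap\mu^{-1}(\mu(x))$ for every $x\in U$.
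\item The spaces $\iota_\gamma(\Lie T_{U,\gamma})$ together span $TU$, and $U$ is symplectic.
\end{enumerate}
\end{lemma}
\begin{proof}
Semialgebraic stratification gives (i). Property (ii) holds at $x$ whenever $\mu(x)$ topologically generates $T_{U,\gamma}$. The set where it fails is thus a semialgebraic subset of a countable union of proper analytic subsets of $U$. It has dimension less than $d$, and we remove its closure. By analyticity, passing to a nonempty open subset of $U$ does not change $T_{U,\gamma}$.

By (ii), the span $E$ in (iii) is contained in $T_xU$. If $u\in T_xU$, then $p_\gamma u$ is a logarithmic derivative of $\mu$, so it lies in $\Lie T_{U,\gamma}$. If also $\omega(E,u)=0$, then (\ref{duality}) gives $|p_\gamma u|^2=0$ for all $\gamma$, and so $u=0$. Thus $\omega$ embeds $T_xU$ in $E^*$, which proves (iii).
\end{proof}

Let $Y$ be an infinite orbit, let $Z$ be its Zariski closure, and put $d=\dim Z$. Call a subset of $\R$ \emph{small} if its Zariski closure has dimension less than $d$. Define
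$$\Omega=\bigcap_{W\text{ small}}\overline{Y\setminus W}.$$
This set is compact, nonempty and $\Gamma$-invariant. Call an ultrafilter on $Y$ \emph{general} if it contains no small set. Then $\Omega$ is the set of limits of general ultrafilters. The next lemma allows us to apply arbitrarily long twists before taking a limit.

\begin{lemma}\label{lem_long}
Let $\cU$ be a general ultrafilter, $\tau$ a Dehn twist, and $m:Y\to\ZZ$ any function. Then $y'=\lim_{\cU}\tau^{m(x)}x$ lies in $\Omega$.
\end{lemma}
\begin{proof}
Let $W$ be small and Zariski closed. The $\tau$-invariant set $W'=\bigcap_{j\in\ZZ}\tau^{-j}W$ is already the intersection over $|j|\leq J$, for some $J$. For $x\notin W'$, one of the points $\tau^{m(x)+j}x$ with $|j|\leq J$ therefore lies outside $W$. A single $j$ works for $\cU$-almost all $x$, and so $\tau^jy'\in\overline{Y\setminus W}$. By compactness, the closure of the $\tau$-orbit of $y'$ meets $\Omega$. Since that closure is minimal, it is contained in $\Omega$.
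\end{proof}

\begin{lemma}\label{lem_big}
The set $\Omega$ is not small.
\end{lemma}
\begin{proof}
Suppose its Zariski closure $Z_1$ is small. Choose $y\in\Omega$ in a component $U$ of $Z_1^0$, and a general ultrafilter $\cU$ converging to $y$. Since $U$ is symplectic, it has a tubular neighborhood modelled on the symplectic complement of $TU$. For $\cU$-almost all $x$ we have $x\notin Z_1$. So $x$ is the displacement of a point $\bar x\in U$ by $\epsilon(x)u(x)$, where $\epsilon(x)>0$ and $u(x)$ is a unit vector in this complement. Put $u=\lim_\cU u(x)$, and choose $\gamma$ with $\xi=p_\gamma u\neq0$.

Let $D=\mu(y)$. By the slice theorem for conjugation, we can choose representatives $\rho_x$ smoothly for $x$ near $y$, so that $\rho_y(\gamma)=D$ and every $\rho_x(\gamma)$ commutes with $D$. By Lemma \ref{lem_regular}(i), $\rho_{\bar x}(\gamma)$ equals $\mu(\bar x)$ and is central in the centralizer of $D$. Thus
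$$\rho_x(\gamma)=\exp\big(\epsilon(x)\xi(x)\big)\,\mu(\bar x),\qquad\lim_\cU\xi(x)=\xi,$$
and the two factors commute.

For real $s$, take $m(x)=\lfloor s/\epsilon(x)\rfloor$. Then $\rho_x(\gamma)^{m(x)}$ converges along $\cU$ to $\exp(s\xi)t$ for some $t\in T_{U,\gamma}$. Lemma \ref{lem_long} shows that $[\exp(s\xi)t\cdot\rho_y]\in Z_1$. By Lemma \ref{lem_regular}(ii), $[\exp(s\xi)\cdot\rho_y]\in Z_1$ for every $s$. Hence $\iota_\gamma\xi\in T_yU$, and $|\xi|^2=\omega(\iota_\gamma\xi,u)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_orbits}]
A finite orbit is a symplectic submanifold of dimension zero, so let $Y$ be infinite. Let $U$ be a component of $Z^0$, let $y\in\Omega\cap U$, and let $\cU$ be a general ultrafilter converging to $y$.

For each nontrivial character $\chi$ of $T_{U,\gamma}$, the set $\{x\in U\,|\,\chi(\mu(x))=1\}$ is small. So the Haar measures of the groups $\overline{\langle\mu(x)\rangle}$ converge along $\cU$ to that of $T_{U,\gamma}$. Given $t\in T_{U,\gamma}$, we can therefore choose $m(x)$ with $\lim_\cU\mu(x)^{m(x)}=t$. Lemma \ref{lem_long} gives $t\cdot y\in\Omega$. By Lemma \ref{lem_regular}(iii), $\Omega\cap U$ is invariant under the local flows of vector fields spanning $TU$. It is thus open and closed in $U$, and so $U\subset\Omega$.

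Consequently $N=\Omega\cap Z^0$ is a union of components of $Z^0$. It is a semialgebraic symplectic submanifold, and it is nonempty by Lemma \ref{lem_big}. As $N$ is open in $Z$ and contained in $\overline Y$, it meets $Y$. Translating by $\Gamma$, we see that each point of $Y$ has a neighborhood in $Z$ which is a $d$-manifold contained in $\Omega$. The set $Z^0$ is dense in such a neighborhood. Hence $\overline Y=\overline N$.

If $Z=\R$, then $N$ is open in $\R$. By Proposition \ref{prop_ergodic}, the closed invariant set $\overline Y$ has full measure, and so equals $\R$.
\end{proof}

\appendix
\section[Appendix]{Rotations of the Plane and Invariant Measures}

It remains to prove Lemma \ref{lem_null}. The action on $H$ is a specialization of the Gassner representation, and is the hypergeometric monodromy studied in \cite{DM}. We use Furstenberg's lemma in the following form \cite[Cor.~3.2.2]{Zim}. If a subgroup of $\mathrm{PGL}(H)$ preserves a probability measure on $\PP(H)$, then either it is relatively compact, or a subgroup of finite index preserves a proper nonzero subspace.

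\vspace{12pt}

\noindent\textbf{The Generators.} For $1\leq k<n$, let $\tau_k$ be the pure braid that conjugates $T_k$ and $T_{k+1}$ by their product. Its linearization applies $R_kR_{k+1}$ to $w_k$ and $w_{k+1}$. By (\ref{rotation}),
$$\tau_k(w)=w+e_k(w)d_k,\qquad e_k(w)=w_{k+1}-w_k,$$
where $d_k$ has entries $z_k(1-z_{k+1})$ and $z_k-1$ in positions $k$ and $k+1$, and zeros elsewhere. Since $\ell$ is invariant, $d_k$ defines an element of $H$. The matrix $(e_j(d_k))$ is tridiagonal, with
\begin{equation}\label{tridiag}
e_{k-1}(d_k)=z_k(1-z_{k+1}),\qquad e_k(d_k)=z_kz_{k+1}-1,\qquad e_{k+1}(d_k)=1-z_k.
\end{equation}
The entries next to the diagonal are nonzero, so its rank is at least $n-2=\dim H$. Thus the $d_k$ span $H$, and each $\tau_k-1$ has rank one.

Let $\Lambda\subset\mathrm{GL}(H)$ be the group generated by the $\tau_k$. The $e_k$ have no common zero in $H\setminus\{0\}$. A nonzero invariant subspace therefore contains some $d_k$, and by (\ref{tridiag}) it contains all of them. Hence $\Lambda$ is irreducible.

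\begin{proof}[Proof of Lemma \ref{lem_null}]
Suppose there is an invariant measure. The determinants in $\Lambda$ have modulus one. If $\Lambda$ were relatively compact modulo scalars, it would thus preserve a definite form. By Schur's lemma $Q$ would be definite, and the null cone would be empty. So some normal subgroup $\Lambda'$ of finite index is reducible, and $\Lambda'$ is not relatively compact.

Let $W$ be an irreducible $\Lambda'$-submodule. For some $k$ we have $\tau_kW\neq W$, and then
$$W\cap\ker e_k\subset W\cap\tau_kW=0.$$
So $W$ is a line. Its translates span $H$, and hence $H$ is a sum of weight spaces for $\Lambda'$, permuted transitively by $\Lambda$. Some weight is nonunitary, and therefore all of them are. The form $Q$ pairs the weight $\chi$ with the distinct weight $\bar\chi^{-1}$, which we call its partner. The argument just used for $W$ shows that the weight spaces are lines.

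Since $\tau_k-1$ has rank one, $\tau_k$ permutes these lines either trivially or by a transposition. In the first case it would rescale one line while fixing its partner pointwise, contrary to the invariance of $Q$. In the second case it must exchange two partners, because it respects the pairing. By transitivity there are only two lines, so $n=4$.

Now $\tau_1$ and $\tau_2$ are antidiagonal, and so have trace zero. By (\ref{tridiag}), $z_1z_2=z_2z_3=-1$. The product $\tau_1\tau_2$ is diagonal, with determinant $1$ and trace
$$2+e_1(d_1)+e_2(d_2)+e_1(d_2)e_2(d_1)=z_2+\bar z_2.$$
Its eigenvalues on the two partner lines are therefore $z_2$ and $\bar z_2$. Invariance of $Q$ gives $z_2^2=1$. Then $z_2=-1$ and $z_1=1$, which is impossible.
\end{proof}

\end{document}
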